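\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{theorem}
\usepackage{amssymb}
\usepackage{latexsym}
\usepackage{a4wide}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newenvironment{rem}{\medskip\noindent{\bf Remark.}}{\par\medskip}
\newenvironment{pf}[1][Proof]{\noindent{\bf #1.}}{\hbox{}\hfill $\Box$\par\medskip}

\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\pp}{\mathfrak{p}}

\begin{document}

\title{A short uniform proof of Elashvili's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\g$ be a semisimple Lie algebra over an algebraically closed field of
characteristic $0$. Elashvili's conjecture says that the centralizer of any
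$x\in\g$ has index equal to the rank of $\g$. The known proofs go through the
classification of nilpotent orbits, and need a computer for exceptional types.
We give a short proof that treats all $\g$ and all $x$ at once. It consists of
putting $x+ta$, with $a$ generic, into a Borel subalgebra, and differentiating
with respect to $a$.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $k$ be an algebraically closed field of characteristic $0$, and let $K$ be
a finite-dimensional Lie algebra over $k$. A linear function $f\in K^*$ gives
an alternating form $(y,z)\mapsto f([y,z])$ on $K$, whose radical we denote by
$K^f$. The smallest value of $\dim K^f$ is called the index of $K$, and is
written $\ind(K)$. The index of a semisimple Lie algebra $\g$ is its rank.
Elashvili conjectured that the same value is taken by all centralizers
$C_\g(x)=\{y\in\g\mid [x,y]=0\}$. The purpose of this paper is to give a
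simple proof of this statement.

\begin{thm}\label{thm:main}
For every semisimple Lie algebra $\g$ over $k$ and every $x\in\g$ we have
$\ind(C_\g(x))=\rank(\g)$.
\end{thm}

The inequality $\ind(C_\g(x))\geq\rank(\g)$ is due to Vinberg (see
\cite{panyushev}), and the difficulty lies in the opposite one. Earlier
treatments start by reducing to $\g$ simple and $x$ nilpotent. Panyushev
\cite{panyushev} dealt with some classes of nilpotent elements, and Yakimova
\cite{yakimova} with the classical Lie algebras. De Graaf \cite{degraaf}
completed the proof of Theorem \ref{thm:main}, by computing a representative
of each nilpotent orbit in the exceptional types and checking it in {\sf GAP}.
(The other application in \cite{degraaf}, to centralizers of commuting pairs,
is a separate matter that we do not consider.) A case-free argument had been
proposed by Charbonnel \cite{charbonnel}, but Rybnikov found a gap in it; see
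\cite{ppy}. The closest approach to a general proof that we know of is that of
Charbonnel and Moreau \cite{charmor}. They use a criterion of Bolsinov
\cite{bolsinov} to reduce to rigid nilpotent orbits, and then study those by
means of Slodowy slices. One orbit in $E_7$ and six in $E_8$ are left, and for
these they use {\sf GAP}.

The proof given here uses no classification, no reduction to nilpotent
elements and no machine calculation. It relies only on the textbook facts
collected in Section \ref{sec:prelim}. In Section \ref{sec:borel} we find a
Borel subalgebra containing $x+ta$, where $a$ is the generic element of $\g$,
and we differentiate it. In Section \ref{sec:index} the theorem is deduced by
linear algebra. Vinberg's inequality is obtained along the way.

Several ingredients have a history. The line $x+ta$ is the basic object of the
argument shift method of Mishchenko and Fomenko, which Bolsinov
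\cite{bolsinov} connected with the index of centralizers. Limits of
centralizers of regular elements appear in the work on rigid orbits in
\cite{charbonnel}, \cite{charmor}. Generic lifts of a nilpotent element to
$\g[[t]]$ were studied by Kazhdan and Lusztig (\cite{kl}, \S 9). Lemma
\ref{lem:borel} amounts to lifting an arc to Grothendieck's simultaneous
resolution, and our use of the Bruhat decomposition is modelled on the usual
proof that Springer fibres are isotropic (cf. \cite{cg}, \S 3.3). The idea of
controlling a symplectic form by choosing Borel subalgebras along a curve also
occurs in Ginzburg's paper \cite{ginzburg}. None of the results of these works
is needed below.

\section{Preliminaries on Borel subalgebras}\label{sec:prelim}

In this section we fix notation and recall some standard facts. For the
background we refer to \cite{springer} and \cite{tauvelyu}.

Let $\g$ be semisimple of dimension $n$ and rank $l$, with adjoint group
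$G\subset\GL(\g)$. If $V$ is a subspace of $\g$ and $A$ is a commutative
$k$-algebra, then we write $V_A=V\otimes_k A$. The Killing form $\kappa$ is
extended $A$-bilinearly to $\g_A$. It is nondegenerate and satisfies
$\kappa(y,[z,z'])=\kappa([y,z],z')$. In particular
$C_\g(y)^\perp=[y,\g]$ for $y\in\g$.

Let $D(y)$ be the coefficient of $\lambda^l$ in $\det(\lambda-\ad y)$. This is
a nonzero homogeneous polynomial on $\g$, and $D(y)\neq 0$ precisely when $y$
is regular semisimple. Let $B$ be a Borel subgroup of $G$, with Lie algebra
$\bb\subset\g$. In the following list $E$ is an extension field of $k$, and
$\pp=g\bb_E$ for some $g\in G(E)$.

\begin{enumerate}
\item[(a)] We have $\kappa(\pp,[\pp,\pp])=0$.
\item[(b)] Let $y\in\pp$ with $D(y)\neq 0$. Then $\ad y$ has rank $n-l$ on
$\g_E$, and it is invertible on $\g_E/\pp$. So for $\xi\in\g_E$ the condition
$[y,\xi]\in\pp$ implies $\xi\in\pp$.
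\item[(c)] If $E$ is algebraically closed, then every element of $\g_E$ is
$G(E)$-conjugate to an element of $\bb_E$. Moreover, every element of $G(E)$
can be written as $bwb'$ with $b,b'\in B(E)$ and $w\in G(k)$. (This is the
Bruhat decomposition, with representatives of the Weyl group chosen over $k$.)
\item[(d)] The variety $G/B$ is projective, and $G\to G/B$ has sections
locally in the Zariski topology (over the translates of the big cell).
\item[(e)] Let $H$ be a closed subgroup of $G$, with Lie algebra
$\mathfrak{h}\subset\g$. Let $\partial$ be a $k$-linear derivation of $A$,
applied to matrices entry by entry. Then for $h\in H(A)$ there is a
$u\in\mathfrak{h}_A$ with $(\partial h)h^{-1}=\ad u$.
\end{enumerate}

To see (e), note that $c\mapsto c+\epsilon\,\partial c$ is a homomorphism of
$k$-algebras $A\to A[\epsilon]$, where $\epsilon^2=0$. Hence
$h+\epsilon\,\partial h$ lies in $H(A[\epsilon])$, and so does
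$1+\epsilon(\partial h)h^{-1}$.

We also need the Newton--Puiseux theorem (\cite{serre}, Chapter IV, \S 2): if
$F$ is algebraically closed of characteristic $0$, then every finite extension
of $F((t))$ has the form $F((s))$, where $s^m=t$ for some $m\geq 1$.

\section{Finding a Borel subalgebra along a generic line}\label{sec:borel}

From now on we fix $x\in\g$, and we choose $B$ such that $x\in\bb$. Let
$e_1,\ldots,e_n$ be a basis of $\g$, let $T_1,\ldots,T_n$ be indeterminates,
and let $F$ be an algebraic closure of $k(T_1,\ldots,T_n)$. With a further
indeterminate $t$ we set
$$a=T_1e_1+\cdots+T_ne_n \quad\text{and}\quad X=x+ta.$$
The polynomial $D(X)\in F[t]$ has leading coefficient $D(a)\neq 0$. So $X$ is
regular semisimple.

We work in a field $L=F((s))$ with $s^m=t$, where $m$ is provided by the next
lemma. We put $R=F[[s]]$, and denote reduction modulo $s$ by a bar. Thus
$X\in\g_R$ and $\overline{X}=x$.

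\begin{lem}\label{lem:borel}
For a suitable $m$ there is a $g\in G(R)$ such that $X\in g\bb_R$ and
$\bar g=bw$, with $b\in B(F)$ and $w\in G(k)$.
\end{lem}

\begin{pf}
Apply (c) over an algebraic closure of $F((t))$. This gives a finite extension
$L$ of $F((t))$ and a $g_1\in G(L)$ with $X\in g_1\bb_L$. By the
Newton--Puiseux theorem, $L=F((s))$ with $s^m=t$. As $G/B$ is projective, its
$L$-point $g_1B$ is an $R$-point (clear denominators in homogeneous
coordinates). As $R$ is a local ring, this point lifts to some $g\in G(R)$ by
(d). Then $g\in g_1B(L)$, whence $g^{-1}X\in\bb_L\cap\g_R=\bb_R$. Finally,
write $\bar g=bwb'$ as in (c), and replace $g$ by $g(b')^{-1}$. This does not
change $g\bb_R$.
\end{pf}

We fix such a $g$ and set $\pp=g\bb_L$. This is a Borel subalgebra of $\g_L$
containing $X$. The following lemma is the step that exploits the genericity
of $a$.

\begin{lem}\label{lem:diff}
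For every $v\in\g_R$ there is a $u\in\g_R$ with $\bar u\in\bb_F$ and
$tv+[X,u]\in\pp$.
\end{lem}

\begin{pf}
The conditions are $R$-linear in the pair $(v,u)$, so we may assume that
$v=e_i$. Since the characteristic is $0$, the derivation
$\partial/\partial T_i$ extends to a derivation $\partial$ of $F$. Let it act
on $R=F[[s]]$ coefficient by coefficient. Then $\partial t=0$ and
$\partial x=0$, so that $\partial X=te_i$. By (e) there is a $u\in\g_R$ with
$(\partial g)g^{-1}=\ad u$. Write $X=gY$ with $Y\in\bb_R$. Differentiating
this equation we get
$$te_i=(\partial g)Y+g\,\partial Y=[u,X]+g\,\partial Y.$$
Now $\partial Y\in\bb_R$, because $\bb$ is defined over $k$. Hence
$te_i+[X,u]\in\pp$. Furthermore, $\partial$ commutes with reduction modulo
$s$, and $\partial w=0$. Therefore
$\ad\bar u=(\partial\bar g)\bar g^{-1}=(\partial b)b^{-1}$, and (e) for $H=B$
shows that $\bar u\in\bb_F$.
\end{pf}

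In the next statement $\xi$ and $\xi'$ are allowed to have poles at $s=0$.

\begin{prop}\label{prop:key}
Let $\xi,\xi'\in\g_L$ be such that $[X,\xi]$ and $[X,\xi']$ lie in $t\g_R$.
Then $\kappa(X,[\xi,\xi'])\in sR$.
\end{prop}

\begin{pf}
Write $[X,\xi]=tv$ and $[X,\xi']=tv'$, and let $u,u'$ correspond to $v,v'$ as
in Lemma \ref{lem:diff}. Then $[X,\xi+u]\in\pp$, so $\xi+u\in\pp$ by (b). In
the same way $\xi'+u'\in\pp$. Since also $X\in\pp$, (a) yields
$$0=\kappa(X,[\xi+u,\xi'+u'])
=\kappa(X,[\xi,\xi'])+t\kappa(v,u')-t\kappa(v',u)+\kappa(X,[u,u']).$$
The two middle terms lie in $sR$. The last term lies in $R$ and reduces to
$\kappa(x,[\bar u,\bar u'])$. This is zero by (a), because $x$, $\bar u$ and
$\bar u'$ all belong to $\bb_F$. So the first term lies in $sR$ as well.
\end{pf}

\section{Determining the index}\label{sec:index}

In this section we prove Theorem \ref{thm:main}. Set $K=C_\g(x)$, and let
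$$Z=\{y\in K_F\mid \kappa(a,[y,K_F])=0\}.$$
Then $\ind(K)=\dim_F Z$. Indeed, every element of $K^*$ is the restriction of
$\kappa(c,\cdot)$ for some $c\in\g$. So if $y_1,\ldots,y_r$ is a basis of $K$,
then $r-\ind(K)$ is the largest rank of the matrices
$\big(\kappa(c,[y_i,y_j])\big)$ with $c\in\g$. Their minors are polynomials in
the coordinates of $c$. Hence this largest rank is the rank over $F$ of
$\big(\kappa(a,[y_i,y_j])\big)$, which is $r-\dim_F Z$.

Taking orthogonal complements in $\g_F$, and using $K_F^\perp=[x,\g_F]$, we
get two further descriptions of $Z$:
\begin{equation}\label{eq:Z}
Z=\{y\in K_F\mid [a,y]\in[x,\g_F]\}=\big([x,\g_F]+[a,K_F]\big)^\perp.
\end{equation}

\begin{pf}[Proof of Theorem \ref{thm:main}]
Let $M=[X,\g_L]\cap\g_R$. By (b) this is an $R$-module of rank $n-l$. The
quotient $\g_R/M$ is finitely generated and torsion free, hence free. So $M$
is a direct summand of $\g_R$, and its image $\overline{M}$ in $\g_F$ has
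dimension $n-l$. It is therefore enough to show that $Z=\overline{M}^\perp$.

For $z\in\g_F$ the element $[X,z]$ lies in $M$ and reduces to $[x,z]$. For
$y\in K_F$ the element $[X,t^{-1}y]=[a,y]$ lies in $M$. Hence $\overline{M}$
contains $[x,\g_F]+[a,K_F]$, and \eqref{eq:Z} gives
$\overline{M}^\perp\subset Z$. (This is Vinberg's inequality.)

Conversely, let $y\in Z$ and $v\in M$. By the definition of $M$ there is a
$\xi\in\g_L$ with $[X,\xi]=tv$. By \eqref{eq:Z} there is a $z\in\g_F$ with
$[a,y]+[x,z]=0$. Set $\xi'=t^{-1}y+z$. Then
$$[X,\xi']=t^{-1}[x,y]+[a,y]+[x,z]+t[a,z]=t[a,z].$$
So Proposition \ref{prop:key} applies, and shows that
$$\kappa(v,y+tz)=\kappa([X,\xi],\xi')=\kappa(X,[\xi,\xi'])\in sR.$$
Reducing modulo $s$ we find $\kappa(\bar v,y)=0$. Thus
$Z\subset\overline{M}^\perp$, and we conclude that $\ind(K)=\dim_F Z=l$.
\end{pf}

\begin{rem}
The proof also identifies $Z$. The module $N=C_{\g_L}(X)\cap\g_R$ is a direct
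summand of $\g_R$ of rank $l$, and it is orthogonal to $M$. Hence
$\overline{N}=\overline{M}^\perp=Z$. In other words, for generic $a$ the
stabilizer in $C_\g(x)$ of the linear function $\kappa(a,\cdot)$ is the limit,
as $t\to 0$, of the Cartan subalgebras $C_\g(x+ta)$.
\end{rem}

\end{document}
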